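\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[a4paper,left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]

\def\qc{^{\mathrm{qc}}}
\def\lc{^{\mathrm{lc}}}
\def\R{\mathbb{R}}
\def\I{\mathbb{I}}
\def\SO{\mathrm{SO}}
\def\SL{\mathrm{SL}}
\def\dist{\operatorname{dist}}
\def\diag{\operatorname{diag}}
\def\curl{\operatorname{curl}}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\newcommand{\lin}[1]{\langle #1\rangle}

\title[Recoverable strains of symmetric polycrystals]
{Recoverable strains of symmetric polycrystals for the cubic to tetragonal
phase transformation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{74N15, 74Q15, 49J45}
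\keywords{shape-memory polycrystals, Taylor bound, laminates, convex integration}

\begin{document}

\begin{abstract}
We study the stress-free deformations of shape-memory polycrystals.
Bhattacharya and Kohn conjectured that a cubic to tetragonal polycrystal with
sufficient symmetry has no recoverable strain, to first order in the
transformation strain. We construct polycrystals, which can be chosen isotropic,
that recover all volume-preserving strains up to a fixed fraction of the
transformation strain. The result holds in frame-indifferent nonlinear
elasticity. In the geometrically linear theory a single twinning shear suffices.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

In the variational theory of martensite~\cite{BJ92}, the deformations that a
single crystal recovers on heating are those in the quasiconvex hull of its
energy wells. Most specimens, however, are polycrystals. Their grains constrain
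each other, and some alloys with a good shape-memory effect as single crystals
have almost none as polycrystals. Bhattacharya and Kohn~\cite{BK96,BK97}
explained this by means of the Taylor bound, the set of strains which every grain
can recover on its own. They conjectured that this inner bound gives the correct
dimension of the set of recoverable strains whenever the polycrystal has
sufficient symmetry. In particular, in the geometrically linear theory such a
polycrystal should be rigid if the transformation is cubic to tetragonal or cubic
to trigonal.

This paper is concerned with that conjecture and with its geometrically nonlinear
counterpart. The wells of the volume-preserving cubic to tetragonal
transformation are
\begin{equation}\label{wells}
 K=\bigcup_{i=1}^3\SO(3)U_i\,,\qquad
 U_i=\lambda^{-1}\I+(\lambda^2-\lambda^{-1})\,e_i\otimes e_i\,,
\end{equation}
and $\eps=|\log\lambda|$ measures the transformation strain. A \emph{texture} on
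a bounded open set $\Omega\subset\R^3$ is a map $R:\Omega\to\SO(3)$ which is
constant on each of countably many disjoint open cubes, the grains, that cover
$\Omega$ up to a null set. A matrix $F$ is \emph{recoverable} if there is a
Lipschitz map $y:\R^3\to\R^3$ with
\begin{equation}\label{recoverable}
 Dy(x)R(x)\in K\qc\quad\text{a.e. in }\Omega\,,\qquad
 y(x)=Fx\quad\text{outside }\Omega\,.
\end{equation}
If $\Omega$ is a period cell, this implies the usual condition with periodic
boundary data.

The evidence for the conjecture comes mainly from model problems. Rigidity was
proved in~\cite{BK97} for a planar material with two variants, and scalar models
were analyzed in~\cite{BK97,BS05}. Kohn and Niethammer~\cite{KN00} treated the
planar material in the nonlinear theory and showed that a polycrystal with
sufficient symmetry recovers strains of order at most $\eps^{3/2}$. In three
dimensions the identity is a relative interior point of $K\qc$, by a theorem of
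Dolzmann and Kirchheim~\cite{DK03}, see also~\cite{CDK07}. Every texture
therefore recovers some strain, but this mechanism only yields the order
$\eps^2$. Bounds for a given distribution of orientations are due to
Peigney~\cite{Pe09,Pe16}.\footnote{The author recalls, but has not been able to
verify, that Peigney has also considered non-rigid laminated polycrystals for the
geometrically linear tetragonal problem. No priority is claimed for that special
case.} We are not aware of an earlier symmetric polycrystal which recovers
strains of order $\eps$ in the nonlinear theory, or of a construction from a
single shear.

We show that the conjecture fails in both theories. One step of the nonlinear proof uses the
idea by which Conti and Dolzmann~\cite{CD14} relaxed a planar two-well energy.
For orthonormal vectors $v$, $w$ they describe $F$ by $|Fv|$, $|Fw|$ and
$\det F$, and observe that the shear
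\begin{equation}\label{shear}
 F\mapsto F(\I+t\,v\otimes w)
\end{equation}
moves one of these variables and freezes the others. We use this
inside a grain to show that $K\qc$ contains a box with sides of order $\eps$ and $\eps^2$. Across a grain
boundary with normal $w$ a shear of the same form leaves the lengths in the interface and the volume
unchanged, and in three dimensions there is a plane of directions $v$ to choose
from. Two grains can thus share their tangential strains and each contribute a
different shear. Our results are the following.

\begin{theorem}\label{thmnonlinear}
There is $c>0$ with the following property. Let $K$ be as in~\eqref{wells} with
$0<\eps\le1$, and let $\Omega\subset\R^3$ be bounded and open. Then there is a
texture on $\Omega$, with at most $32$ orientations, for which every $F$ with
\[
 \det F=1\,,\qquad \dist(F,\SO(3))\le c\,\eps
\]
is recoverable. The maps $y$ in~\eqref{recoverable} can be chosen bi-Lipschitz.
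\end{theorem}

In the second statement $\cS$ is the space of symmetric traceless $3\times3$
matrices, $\cE u$ is the symmetric part of $Du$, and a \emph{unit shear} is a
matrix $(v\otimes w+w\otimes v)/\sqrt2$ with $v$, $w$ orthonormal.

\begin{theorem}\label{thmlinear}
Let $E$ be a unit shear and let $\Omega\subset\R^3$ be bounded and open. Then
there are a texture $R$ on $\Omega$ and a linear map $S\mapsto u_S$ from $\cS$ to
$\bigcap_{p<\infty}W^{1,p}_0(\Omega;\R^3)$ such that, for all $S\in\cS$,
\[
 S+\cE u_S(x)=\gamma_S(x)\,R(x)ER(x)^T\quad\text{a.e. in }\Omega\,,
\]
where the scalar $\gamma_S$ is constant on each grain and $|\gamma_S|\le20\,|S|$.
\end{theorem}

Remarks.
\begin{enumerate}
\item In each theorem one texture serves all strains at once, and the
deformations are exactly free of stress. No limit of separated length scales is
taken.
\item By assembling rotated copies one obtains textures with the same recoverable
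strains which are periodic with cubic symmetry, or statistically isotropic, see
Section~\ref{secsymmetry}.
\item The order $\eps$ is optimal. A recoverable $F$ has determinant one and, by
convexity, operator norm at most $e^{2\eps}$.
\item In the linear theory the stress-free strains of a single crystal form the
convex hull of the variants $\eta(3\nu\otimes\nu-\I)$, see~\cite{Bh93}. The unit
vector $\nu$ runs through the axes of the cube in the tetragonal case and through
its diagonals in the trigonal case. In both cases the hull contains $tE$ for a
unit shear $E$ and all $|t|\le\sqrt2|\eta|$. Theorem~\ref{thmlinear} therefore
gives polycrystals which recover every $S\in\cS$ with $|S|\le\sqrt2|\eta|/20$.
The constant is not optimized.
\item The textures are strongly correlated and have grains of arbitrarily small
size. Section~\ref{secgrains} states what is not covered.
\end{enumerate}

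For compact $K$, the hull $K\qc$ consists of the matrices which cannot be
separated from $K$ by a quasiconvex function. We only use that it contains the
lamination hull $K\lc$, the smallest superset of $K$ which contains every segment
whose endpoints belong to it and differ by a matrix of rank one. We write
$a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\lin{\,\cdot\,}$ for the linear
span. Matrices carry the Euclidean norm $|\cdot|$, and linear maps on $\cS$ the
operator norm $\|\cdot\|$. A \emph{rotated copy} of a subspace $V\subset\cS$ is a
space $QVQ^T$ with $Q\in\SO(3)$. The letter $M$ denotes universal constants which
may change from line to line.

\section{Proof}\label{proofs}

We first construct a laminate of order five which splits every $S\in\cS$ into
multiples of $32$ fixed unit shears, with normals that do not depend on $S$. At
finite strain this laminate produces errors of second order, which are absorbed
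by the thickness of $K\lc$. Convex integration then turns the laminate into a
texture. In the linear theory there is no thickness, and a separate argument
provides the open set needed for convex integration. Steps 1--4 prove
Theorem~\ref{thmnonlinear}, and Steps 5 and 6 prove Theorem~\ref{thmlinear}.

\medskip

\textit{Step~1: From one shear to five.}
For a unit vector $n$ let $\Gamma_n=\{b\odot n: b\perp n\}\subset\cS$. The
orthogonal projection of $\cS$ onto this plane is given by
\begin{equation}\label{projection}
 \pi_nS=2\bigl(Sn-(n\cdot Sn)n\bigr)\odot n\,,\qquad
 |\pi_nS|^2=2\,|Sn-(n\cdot Sn)n|^2\,.
\end{equation}
We set $\tau_n=\id-\pi_n$. Conjugation by the half-turn about $n$ acts on $\cS$
as $\tau_n-\pi_n$. Let $E_{ij}=\sqrt2\,e_i\odot e_j$ for $i\neq j$, let $\cD$ be
the plane of diagonal matrices in $\cS$, and define
\begin{alignat*}{3}
 V_0&=\lin{E_{13}}\,,&\qquad V_1&=\lin{E_{13},E_{23}}\,,&\qquad
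 V_2&=\lin{E_{12},E_{13},E_{23}}\,,\\
 V_3&=\cD+\lin{E_{12}}\,,& V_4&=\cD+\lin{E_{12},E_{13}}\,,& V_5&=\cS\,.
\end{alignat*}
We claim that for $j=1,\dots,5$ there are a unit vector $n$, a linear map
$b:V_j\to n^\perp$ and two rotated copies $V^\pm$ of $V_{j-1}$ such that
\begin{equation}\label{split}
 S\pm b(S)\odot n\in V^\pm\,,\qquad |S\pm b(S)\odot n|\le m_j|S|
 \qquad\text{for all }S\in V_j\,,
\end{equation}
where $m_3=\sqrt{3/2}$ and $m_j=2$ otherwise.

For $j\ne3$ there is an orthogonal decomposition $V_j=N\oplus\Gamma_n$ with
$\Gamma_n=\lin{E^+,E^-}$, as in the following table.
\[
\begin{array}{c|c|c|c}
 j & n & N & E^+,\ E^-\\ \hline
 1 & e_3 & \{0\} & E_{13},\ E_{23}\\
 2 & e_1 & \lin{E_{23}} & E_{12},\ E_{13}\\
 4 & e_1 & \cD & E_{12},\ E_{13}\\
 5 & e_2 & \cD+\lin{E_{13}} & E_{12},\ E_{23}
\end{array}
\]
The spaces $V^\pm=N+\lin{E^\pm}$ arise from $V_{j-1}$ by permuting the
coordinates, so they are rotated copies of it. For $S=S'+\alpha E^++\beta E^-$
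with $S'\in N$ define $b(S)$ by $b(S)\odot n=\alpha E^+-\beta E^-$. The two
matrices in~\eqref{split} are then $S'+2\alpha E^+$ and $S'+2\beta E^-$, and the
claim follows.

For $j=3$ let $\nu=(1,1,1)/\sqrt3$. If $S\in V_2$ and
$s=(S_{23},S_{13},S_{12})$, then $|S|^2=2|s|^2$, and $S\nu+s/\sqrt3$ is parallel
to $\nu$. By~\eqref{projection},
\[
 |\pi_\nu S|^2\le\tfrac23|s|^2=\tfrac13|S|^2\,,\qquad\text{hence}\qquad
 |\tau_\nu S|^2\ge\tfrac23|S|^2\,.
\]
Take $n=e_3$ and $V^+=QV_2Q^T$, where $Q\in\SO(3)$ maps $\nu$ to $n$. Both $V^+$
and $\Gamma_n^\perp=V_3$ have dimension three. Therefore $\tau_n:V^+\to V_3$ is
bijective, and its inverse has norm at most $\sqrt{3/2}$. The inverse has the
form $S\mapsto S+b(S)\odot n$. The half-turn about $n$ maps this matrix to
$S-b(S)\odot n$, and we let $V^-$ be the image of $V^+$ under the half-turn. This
proves~\eqref{split}.

Property~\eqref{split} is inherited by rotated copies of $V_j$. We apply it five
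times, starting from $V_5=\cS$. For the words $\sigma$ in the letters $+$, $-$ of
length at most five we obtain linear maps $L_\sigma:\cS\to\cS$ with
\begin{equation}\label{tree}
 L_\emptyset=\id\,,\qquad
 L_{\sigma\pm}S=L_\sigma S\pm b_\sigma(S)\odot n_\sigma\,.
\end{equation}
Here $n_\sigma$ is a unit vector and $b_\sigma:\cS\to n_\sigma^\perp$ is linear.
Any two unit shears are conjugate by a rotation. Given a unit shear $E$, there
are thus rotations $R_\sigma$ and linear functionals $\ell_\sigma$ such that, for
the $32$ words of length five,
\begin{equation}\label{leaves}
 L_\sigma S=\ell_\sigma(S)\,R_\sigma ER_\sigma^T\,,\qquad
 \|\ell_\sigma\|\le16\sqrt{3/2}<20\,.
\end{equation}

\medskip

\textit{Step~2: A box in $K\lc$.}
We write $C=F^TF$ and define
\[
 \cB_\kappa=\bigl\{F\in\SL(3):\ |C_{ii}-1|<\kappa\eps\ \text{ for all }i\,,\quad
 |C_{ij}|<\kappa\eps^2\ \text{ for }i\ne j\bigr\}\,.
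\]
We show that $\cB_\kappa\subset K\lc$ for a universal $\kappa>0$. This is an
anisotropic form of the result in~\cite{DK03,CDK07}. Note that $K\lc$ is
invariant under rotations from the left and under permutations of the
coordinates.

We begin with the planar two-well hull of~\cite{BJ92}, following the argument
of~\cite{CD14}. Let $v,w=(1,\pm1)/\sqrt2$. Suppose that
$\diag(\mu_1,\mu_2,\rho)\in K\lc$ has positive entries, and put
$r^2=(\mu_1^2+\mu_2^2)/2$. Then, for $G\in\R^{2\times2}$,
\begin{equation}\label{twowell}
 \det G=\mu_1\mu_2\,,\quad |Gv|\le r\,,\quad|Gw|\le r
 \qquad\Longrightarrow\qquad\diag(G,\rho)\in K\lc\,.
\end{equation}
Indeed, along the line~\eqref{shear} through $G$ the determinant and $Gv$ are
constant, whereas $|Gw|$ is unbounded in both directions. So $G$ lies on a
rank-one segment with $|Gw|=r$ at both ends. After a second lamination, with $v$
and $w$ exchanged, we may assume $|Gv|=|Gw|=r$. The value of the determinant then
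forces $Gv\cdot Gw=\pm(\mu_1^2-\mu_2^2)/2$. Hence $G^TG$ is
$\diag(\mu_1^2,\mu_2^2)$ or $\diag(\mu_2^2,\mu_1^2)$, which
proves~\eqref{twowell}.

For diagonal $G$, the implication~\eqref{twowell} says that two logarithmic
stretches may be moved towards each other with their sum fixed. Let
$\eta=\log\lambda$ and let $\xi\in\R^3$ satisfy $\sum_i\xi_i=0$ and
$|\xi_i|\le\eps$. Both of the moves
\[
 (2\eta,-\eta,-\eta)\ \longrightarrow\ (\xi_1,\eta-\xi_1,-\eta)\
 \longrightarrow\ (\xi_1,\xi_2,\xi_3)
\]
are of this kind, because $|\xi_i/\eta|\le1$. Consequently
\begin{equation}\label{diagonal}
 \diag(e^{\xi_1},e^{\xi_2},e^{\xi_3})\in K\lc\,.
\end{equation}

Now let $F\in\cB_\kappa$ with $\kappa$ small. For $\{i,j,k\}=\{1,2,3\}$ let $C'$
be the $2\times2$ block of $C$ with indices $i$, $j$, and let
$q=(C_{ik},C_{jk})$. On the line $F(\I+t\,b\otimes e_k)$ with $b\perp e_k$ the
determinant and $C'$ are constant, and $q$ becomes $q+tC'b$. We choose $b$ with
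$C'b=(q_1,-q_2)$. Then $F$ is the midpoint of a rank-one segment at whose ends
$q$ is replaced by $(2q_1,0)$ and $(0,2q_2)$. Since
$C_{kk}=1/\det C'+q\cdot(C')^{-1}q$, both ends belong to $\cB_{M\kappa}$. We
apply this with $k=3$, after which $C_{23}=0$ or $C_{13}=0$. We apply it again
with $k=1$ in the first case and with $k=2$ in the second. At most one
off-diagonal pair of entries then remains.

It therefore suffices to treat $F=\diag(G,1/d)\in\cB_{M\kappa}$ with
$d=\det G>0$. Here $|\log d|\le M\kappa\eps$, and
\[
 \max\{|Gv|^2,|Gw|^2\}
 =\sqrt{d^2+C_{12}^2+\tfrac14(C_{11}-C_{22})^2}+|C_{12}|
 \le d\,(1+M\kappa\eps^2)\,.
\]
We fix $\kappa$ so small that $|\log d|\le\eps$ and that the right-hand side is
at most $d\cosh\eps$. Put $\mu_{1,2}=\sqrt d\,e^{\pm\eps/2}$ and $\rho=1/d$. Then
$\diag(\mu_1,\mu_2,\rho)\in K\lc$ by~\eqref{diagonal}, and $r^2=d\cosh\eps$. Thus
\eqref{twowell} gives $F\in K\lc$.

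\medskip

\textit{Step~3: The laminate at finite strain.}
We use Step~1 with the unit shear $E=\diag(1,-1,0)/\sqrt2$. For $S\in\cS$ with
$|S|\le1$ we replace the sums in~\eqref{tree} by shears of the
form~\eqref{shear},
\begin{equation}\label{nonlineartree}
 F_\emptyset(S)=\exp S\,,\qquad
 F_{\sigma\pm}(S)=F_\sigma(S)\bigl(\I\pm b_\sigma(S)\otimes n_\sigma\bigr)\,.
\end{equation}
All these matrices have determinant one. Expanding the products gives
$|F_\sigma^TF_\sigma-\I-2L_\sigma S|\le M|S|^2$. For words of length five we
obtain from~\eqref{leaves}
\[
 \bigl|(F_\sigma R_\sigma)^T(F_\sigma R_\sigma)-\I-2\ell_\sigma(S)E\bigr|
 \le M|S|^2\,.
\]
Let $X=\{S\in\cS:|S|\le\delta\eps\}$. Since $E$ is diagonal, for $S\in X$ the
diagonal entries of $(F_\sigma R_\sigma)^T(F_\sigma R_\sigma)-\I$ are bounded by
$M\delta\eps$, and the other entries by $M\delta^2\eps^2$. For a universal
$\delta>0$ we conclude that
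\begin{equation}\label{inbox}
 F_\sigma(S)R_\sigma\in\cB_\kappa\qquad
 \text{for all }S\in X\text{ and all }\sigma\text{ of length five.}
\end{equation}
If $c$ is small, every $F$ as in Theorem~\ref{thmnonlinear} has the form
$Q\exp S$ with $Q\in\SO(3)$ and $S\in X$. By frame indifference it remains to
find one texture for which all the matrices $\exp S$, $S\in X$, are recoverable.

\medskip

\textit{Step~4: The texture in the nonlinear theory.}
We use the volume-preserving construction of M\"uller and
\v{S}ver\'ak~\cite{MS99}, and carry it out for all $S\in X$ simultaneously. We
work in the space of continuous maps $G:X\to\SL(3)$ with the uniform metric. Let
$\cU_0$ be the set of all $G$ for which there is a word $\sigma$ of length five
with $G(S)R_\sigma\in\cB_\kappa$ for all $S\in X$. For $j\ge1$ let $\cU_j$ be the
set of all $G$ for which there are a unit vector $n$, a continuous map
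$b:X\to n^\perp$ and $\mu\in[0,1]$ such that
\begin{equation}\label{defU}
 G(\I+t\,b\otimes n)\in\cU_{j-1}\qquad\text{for }t=-\mu\text{ and }t=1-\mu\,.
\end{equation}
These sets are increasing, bounded and open. Shears with the same $b$ and $n$
form a one-parameter group, so \eqref{defU} implies
$G(\I+t\,b\otimes n)\in\cU_j$ for all $t\in[-\mu,1-\mu]$. By
\eqref{nonlineartree} and~\eqref{inbox} the map $S\mapsto\exp S$ belongs to
$\cU_5$.

We call a family $y=(y_S)_{S\in X}$ of smooth volume-preserving diffeomorphisms
of $\R^3$ \emph{admissible} if it has three properties. The maps $y_S(x)$ and
$Dy_S(x)$ are continuous in $(S,x)$. Outside a fixed compact subset of $\Omega$
one has $y_S(x)=(\exp S)x$. For each $x$, the map $Dy(x):S\mapsto Dy_S(x)$ lies
in $\cU_5$. The affine family is admissible.

\smallskip
\emph{Claim.} Let $y$ be admissible, let $A\subset\Omega$ be open, and let
$Dy\in\cU_j$ on $A$ for some $1\le j\le5$. Then there is an admissible family
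$\tilde y$ which agrees with $y$ outside a compact subset of $A$ and satisfies
$D\tilde y\in\cU_{j-1}$ on an open subset of $A$ of measure at least $|A|/2$.
\smallskip

By continuity, the data $n$, $b$, $\mu$ for which~\eqref{defU} holds with
$G=Dy(x_0)$ serve all $x$ near $x_0$. By Vitali's theorem there are finitely many
disjoint closed balls $B\subset A$, of total measure at least $\frac34|A|$, on
each of which one choice of the data works. Fix such a ball. Let $\chi$ be a
smooth function with values in $[0,1]$, supported in the interior of $B$ and
equal to one on most of $B$. Let $h$ be a smooth $1$-periodic function with
$-\mu\le h''\le1-\mu$, such that $h''$ equals one of these two bounds on
intervals which fill most of a period. For $k\in\mathbb N$ define
\begin{equation}\label{wave}
 \psi_k(x)=k^{-2}\chi(x)\,h(k\,n\cdot x)\,,\qquad
 Z_k=\curl(\psi_k\,b\times n)=(n\cdot\nabla\psi_k)\,b-(b\cdot\nabla\psi_k)\,n\,,
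\end{equation}
where $b=b(S)$. The field $Z_k$ is divergence free. Set
$t_k(x)=\chi(x)h''(k\,n\cdot x)$. Since $b\perp n$, we have, uniformly in $S$
and $x$,
\begin{equation}\label{waveestimate}
 Z_k=O(k^{-1})\,,\qquad Z_k\cdot n=O(k^{-2})\,,\qquad
 DZ_k=t_k\,b\otimes n+O(k^{-1})\,.
\end{equation}
Let $\varphi_k$ be the time-one map of the flow of $Z_k$. It preserves volume and
is the identity outside the support of $\chi$. Along the trajectory which starts
at $x$, both the position and the phase $k\,n\cdot x$ change by $O(k^{-1})$. On
the whole trajectory $DZ_k$ therefore equals $t_k(x)\,b\otimes n+O(k^{-1})$. The
linearized flow equation and $(b\otimes n)^2=0$ give
$D\varphi_k=\I+t_k\,b\otimes n+O(k^{-1})$. For $\tilde y_S=y_S\circ\varphi_k$ we
obtain
\[
 D\tilde y(x)=Dy(x)\bigl(\I+t_k(x)\,b\otimes n\bigr)+o(1)
 \qquad\text{as }k\to\infty\,,
\]
uniformly on $X\times B$. The leading term lies in a fixed compact subset of
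$\cU_j$. Where $t_k\in\{-\mu,1-\mu\}$, it lies in a fixed compact subset of
$\cU_{j-1}$. For suitable $\chi$ and $h$ and large $k$, the latter happens on a
set of measure at least $\frac34|B|$. The set $\{D\tilde y\in\cU_{j-1}\}$ is open
and $(\frac34)^2>\frac12$, so the claim is proved.

Given an admissible family and an open set $A\subset\Omega$, five applications of
the claim yield $Dy\in\cU_0$ on an open subset of $A$ of measure at least
$|A|/32$. In this subset we choose finitely many disjoint closed cubes, of total
measure at least $|A|/64$, on each of which a single word $\sigma$ satisfies
$Dy_S(x)R_\sigma\in\cB_\kappa$ for all $x$ and $S$. We declare the interior of
such a cube to be a grain with orientation $R_\sigma$, remove the closed cubes
from $A$, and repeat.

Starting from $A=\Omega$ and the affine family, this produces a texture and a
sequence of admissible families $y^m$. The maps $y^m_S$ are uniformly
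bi-Lipschitz, because $\cU_5$ is bounded and the determinant is one. On each
grain they are eventually independent of $m$, and the grains are dense in
$\Omega$. Hence $y^m_S$ converges uniformly to a bi-Lipschitz map. By Step~2 the
limit satisfies~\eqref{recoverable} with $F=\exp S$. This proves
Theorem~\ref{thmnonlinear}.

\medskip

\textit{Step~5: An open hull in the linear theory.}
Now $E$ is any unit shear, and we work in the space of linear maps
$T:\cS\to\cS$. Let
\[
 \cV_0=\bigl\{S\mapsto\ell(S)\,RER^T:\ R\in\SO(3)\,,\ \|\ell\|<20\bigr\}\,.
\]
We call two maps \emph{compatible} if the range of their difference is contained
in $\Gamma_n$ for some $n$. Let $\cV_j$ be the union of all segments between
compatible elements of $\cV_{j-1}$, and let $\cV=\bigcup_j\cV_j$. All elements of
$\cV$ have norm less than $20$. Composing \eqref{tree} and~\eqref{leaves} with
$T$ shows that
\begin{equation}\label{unitball}
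 \|T\|\le1\quad\Longrightarrow\quad T\in\cV\,.
\end{equation}

We prove that $\cV$ is open. Compatibility is invariant under translations. A
segment between compatible interior points of $\cV$ therefore consists of
interior points, and it suffices to show that every $T_*\in\cV_0$ is an interior
point. The idea is to insert thin layers of the material described
by~\eqref{unitball}, almost parallel to the shear plane of $T_*$, so that they
are only slightly strained.

Choose an orthonormal basis $f_1,f_2,f_3$ such that $T_*$ takes values in
$\lin{f_1\odot f_2}$. Let $n_1,\dots,n_4$ be the unit vectors in the directions
$f_2\pm sf_1$ and $f_2\pm sf_3$, and write $\pi_i=\pi_{n_i}$ and
$\tau_i=\tau_{n_i}$. Since $\tau_{f_2}T_*=0$, we can fix $s\in(0,1)$ such that
$\|\tau_iT_*\|\le1/4$ for all $i$. The four planes $\Gamma_{n_i}$ together
contain the matrices
\[
 f_3\odot(f_2\pm sf_1)\,,\qquad
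 (1-s^2)\,f_l\odot f_2\pm s\,(f_l\otimes f_l-f_2\otimes f_2)\,,\quad l=1,3\,,
\]
which span $\cS$. Thus $P=\sum_i\pi_i$ is positive definite. The reflections
$f_1\mapsto-f_1$ and $f_2\mapsto-f_2$ permute the four planes, so their actions
on $\cS$ commute with $P$. The multiples of $f_1\odot f_2$ are the only matrices
which change sign under both reflections. Consequently $PT_*=\omega T_*$ for some
$\omega>0$.

For $\theta\in(0,1)$ and a linear map $H:\cS\to\cS$ with $\|H\|\le1/2$ define
\[
 T_0=(1+\omega\theta)T_*\,,\qquad
 T_i=(1-\theta)T_{i-1}+\theta\,(\tau_iT_{i-1}+\pi_iH)\,,\quad i=1,\dots,4\,.
\]
Equivalently, $T_i=T_{i-1}+\theta\pi_i(H-T_{i-1})$, so that $T_i=T_*+O(\theta)$.
If $\theta$ is small, independently of $H$, then $T_0\in\cV_0$ and
$\|\tau_iT_{i-1}+\pi_iH\|\le1$. The map $\tau_iT_{i-1}+\pi_iH$ is compatible with
$T_{i-1}$, and \eqref{unitball} gives $T_i\in\cV$ by induction. Moreover,
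\[
 T_4=T_0+\theta P(H-T_*)+O(\theta^2)=T_*+\theta PH+O(\theta^2)\,.
\]
The error term is affine in $H$, and the estimate is uniform for $\|H\|\le1/2$.
For small $\theta$ the map $H\mapsto T_4$ is thus an affine bijection, and the
preimage of $T_*$ has norm $O(\theta)$. The image of the ball $\|H\|<1/2$ is then
a neighborhood of $T_*$ contained in $\cV$.

\medskip

\textit{Step~6: The texture in the linear theory.}
A \emph{potential} is a linear map $S\mapsto\Psi_S$ from $\cS$ to
$C_c^\infty(\Omega;\R^3)$. We associate with it the maps
$T_\Psi(x):S\mapsto\cE(\curl\Psi_S)(x)$, which take values in $\cS$.

\smallskip
\emph{Claim.} Let $T\in\cV$, let $A\subset\Omega$ be open, and let $\zeta>0$.
Then there is a potential supported in $A$ such that $T+T_\Psi\in\cV$ everywhere,
and such that $T+T_\Psi$ is a constant element of $\cV_0$ on each of finitely
many disjoint closed cubes in $A$ of total measure at least $(1-\zeta)|A|$.
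\smallskip

We argue by induction on the index $j$ with $T\in\cV_j$. For $j=0$ take $\Psi=0$.
Otherwise $T=\mu T^++(1-\mu)T^-$ with $T^\pm\in\cV_{j-1}$ and
$(T^+-T^-)S=b(S)\odot n$, where $b:\cS\to n^\perp$ is linear. Let
$\Psi_S=\psi_k\,b(S)\times n$ as in~\eqref{wave}, with a cut-off $\chi$ supported
in $A$. By~\eqref{waveestimate}, the values of $T+T_\Psi$ lie within $O(k^{-1})$
of the segment $[T^-,T^+]$. By Step~5 they lie in $\cV$ for large $k$. In the
interior of $\{\chi=1\}$ the error term vanishes. For suitable $\chi$, $h$ and
$k$ we therefore have $T+T_\Psi=T^\pm$ on two open sets which fill $A$ up to a
fraction $\zeta/2$. The induction hypothesis, applied in these two sets with
$\zeta/2$, proves the claim.

Suppose now that $\Psi$ is a potential with $\id+T_\Psi\in\cV$ everywhere, and
let $A\subset\Omega$ be open. The values of $\id+T_\Psi$ form a compact subset of
$\cV$. Choose finitely many disjoint closed balls in $A$, with radii at most
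$\varrho$ and total measure at least $|A|/2$. In each of them we interpolate,
with a standard cut-off, between $\Psi$ near the boundary and its second-order
Taylor polynomial at the center, which is used on the ball of half the radius.
This changes $D^2\Psi$ by $O(\varrho)$. For small $\varrho$ we still have
$\id+T_\Psi\in\cV$ everywhere, and $\id+T_\Psi$ is now constant on each of the
smaller balls. We apply the claim there with $\zeta=1/2$. This gives finitely
many disjoint closed cubes, of total measure at least $|A|/32$, on each of which
$\id+T_\Psi$ is a constant map $S\mapsto\ell(S)RER^T$ with $\|\ell\|<20$. Their
interiors become grains with the corresponding orientations $R$. We remove the
closed cubes from $A$ and repeat.

By~\eqref{unitball} we may start from $\Psi=0$ and $A=\Omega$. We obtain a
texture and a sequence of potentials $\Psi^m$. The strains of
$u^m_S=\curl\Psi^m_S$ are bounded by $21|S|$, and on each grain they are
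eventually independent of $m$. Hence they converge in $L^p$ for every $p<\infty$.
By Korn's inequality $u^m_S$ converges in $W^{1,p}_0(\Omega;\R^3)$. The limit
$u_S$ is linear in $S$ and has the properties stated in
Theorem~\ref{thmlinear}. \qed

\section{Discussion}\label{discussion}

\subsection{Symmetric textures and the Taylor bound}\label{secsymmetry}
Let $R$ be a texture on $\Omega_0$ given by Theorem~\ref{thmnonlinear}, and let
$y_F$ be the deformation belonging to $F$. For $Q\in\SO(3)$ the rotated texture
on $Q\Omega_0$ is defined by $R'(Qx)=QR(x)$. It recovers the same ball of
matrices, by means of $y'(Qx)=y_{FQ}(x)$. Translated and rescaled copies do so as
well. The deformations have affine boundary values and a common Lipschitz bound,
so they can be glued. Every texture assembled from countably many such copies
therefore satisfies the conclusion of Theorem~\ref{thmnonlinear}, apart from the
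bound on the number of orientations. The same argument applies to
Theorem~\ref{thmlinear}.

If $\Omega_0$ is a fundamental domain for the rotation group of the unit cube,
its $24$ images give a periodic texture with cubic symmetry. If $\Omega_0$ is a
ball, we may take any random packing of space by balls, up to a null set, whose
law is invariant under rigid motions, and rotate the copies independently
according to Haar measure. The resulting polycrystal is statistically isotropic,
and its orientations are uniformly distributed.

For this polycrystal the Taylor bound is as small as possible. In the linear
theory the stress-free strains of a single crystal satisfy $a\cdot Sa=0$, with
$a=(1,1,1)/\sqrt3$ in the tetragonal case and $a=e_1$ in the trigonal case. Only
$S=0$ satisfies this condition for a dense set of orientations. The Taylor bound
thus has dimension zero, while the recoverable strains have dimension five. This
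disproves the conjecture of~\cite{BK97}.

In the nonlinear theory, $a=(1,1,1)/\sqrt3$ satisfies
$|U_ia|^2=(\lambda^4+2\lambda^{-2})/3\le1+M\eps^2$, and by convexity the same
bound holds on $K\qc$. A matrix in the Taylor bound therefore has determinant one
and operator norm at most $1+M\eps^2$. Its distance from $\SO(3)$ is at most
$M\eps^2$, so the Taylor bound underestimates the recoverable strain by a factor
of order $\eps$.

\subsection{Comparison with two dimensions}
No such construction exists for the planar two-variant material
of~\cite{BK97,KN00}. If $u$ and $u'$ are periodic divergence-free fields in the
plane, the quantity
\[
 (\cE u)_{11}(\cE u')_{12}-(\cE u)_{12}(\cE u')_{11}
\]
has mean zero. If $S+\cE u$ and $S'+\cE u'$ are parallel at every point, it
follows that $S$ and $S'$ are parallel. The recoverable strains of the linear
theory are then confined to a line, and sufficient symmetry reduces the line to a
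point. The difference lies in the space $\Gamma_n$, which is a line in two
dimensions and a plane in three. Four of the five laminations in Step~1 gain one
dimension by combining two independent shears along the same interface.

\subsection{Slip systems and soft elastic modes}
Theorem~\ref{thmlinear} is purely kinematic and applies to other degenerate
crystals. According to the classical count of von Mises~\cite{Mi28}, five
independent slip systems are needed if every grain is to follow an arbitrary
isochoric strain rate; see~\cite{KL98} for crystals with fewer systems. Consider
a rigid-plastic crystal with one slip system, in which the strain rate $\gamma E$
dissipates $\tau_c|\gamma|$. The polycrystals constructed here admit every
$S\in\cS$ as a macroscopic strain rate, with dissipation at most $20\tau_c|S|$
per unit volume. Their yield set is therefore bounded in all deviatoric
directions. Similarly, if the elasticity tensor of a crystal annihilates one unit
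shear, then the effective elastic energy of these polycrystals vanishes on all of
$\cS$. The use of laminates to produce materials with prescribed soft modes goes
back to Milton and Cherkaev~\cite{MC95}, who started from a very stiff and a very
compliant phase.

\subsection{The size of the grains}\label{secgrains}
Our textures have infinitely many grains in each period cell. If the iteration in
Step~4 or Step~6 is stopped, and the remaining set is given any fixed
orientation, one obtains finitely many grains. The deformations are then free of
stress outside a set of arbitrarily small volume, and their strains are uniformly
bounded. We do not know whether a periodic polycrystal with finitely many grains
per cell can recover a five-dimensional set of strains exactly in the linear
theory. Our results also make no statement about a fixed grain structure with
independent random orientations, for which the Taylor bound may well be accurate.
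They show that symmetry alone cannot be the reason for such accuracy.

\begin{thebibliography}{99}

\bibitem{BJ92} J.~M. Ball and R.~D. James,
\emph{Proposed experimental tests of a theory of fine microstructure and the
two-well problem}, Philos. Trans. Roy. Soc. London Ser. A \textbf{338} (1992),
389--450.

\bibitem{Bh93} K.~Bhattacharya,
\emph{Comparison of the geometrically nonlinear and linear theories of
martensitic transformation}, Contin. Mech. Thermodyn. \textbf{5} (1993),
205--242.

\bibitem{BK96} K.~Bhattacharya and R.~V. Kohn,
\emph{Symmetry, texture and the recoverable strain of shape-memory polycrystals},
Acta Mater. \textbf{44} (1996), 529--542.

\bibitem{BK97} K.~Bhattacharya and R.~V. Kohn,
\emph{Elastic energy minimization and the recoverable strains of polycrystalline
shape-memory materials}, Arch. Rational Mech. Anal. \textbf{139} (1997), 99--180.

\bibitem{BS05} K.~Bhattacharya and P.~M. Suquet,
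\emph{A model problem concerning recoverable strains of shape-memory
polycrystals}, Proc. R. Soc. A \textbf{461} (2005), 2797--2816.

\bibitem{CD14} S.~Conti and G.~Dolzmann,
\emph{Relaxation of a model energy for the cubic to tetragonal phase
transformation in two dimensions}, arXiv:1403.4877 (2014).

\bibitem{CDK07} S.~Conti, G.~Dolzmann, and B.~Kirchheim,
\emph{Existence of Lipschitz minimizers for the three-well problem in solid-solid
phase transitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{24}
(2007), 953--962.

\bibitem{DK03} G.~Dolzmann and B.~Kirchheim,
\emph{Liquid-like behavior of shape memory alloys}, C. R. Math. Acad. Sci. Paris
\textbf{336} (2003), 441--446.

\bibitem{KL98} R.~V. Kohn and T.~D. Little,
\emph{Some model problems of polycrystal plasticity with deficient basic
crystals}, SIAM J. Appl. Math. \textbf{59} (1998), 172--197.

\bibitem{KN00} R.~V. Kohn and B.~Niethammer,
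\emph{Geometrically nonlinear shape-memory polycrystals made from a two-variant
material}, M2AN Math. Model. Numer. Anal. \textbf{34} (2000), 377--398.

\bibitem{MC95} G.~W. Milton and A.~V. Cherkaev,
\emph{Which elasticity tensors are realizable?}, J. Eng. Mater. Technol.
\textbf{117} (1995), 483--493.

\bibitem{Mi28} R.~von Mises,
\emph{Mechanik der plastischen Form\"anderung von Kristallen}, Z. Angew. Math.
Mech. \textbf{8} (1928), 161--185.

\bibitem{MS99} S.~M\"uller and V.~\v{S}ver\'ak,
\emph{Convex integration with constraints and applications to phase transitions
and partial differential equations}, J. Eur. Math. Soc. \textbf{1} (1999),
393--422.

\bibitem{Pe09} M.~Peigney,
\emph{A non-convex lower bound on the effective energy of polycrystalline shape
memory alloys}, J. Mech. Phys. Solids \textbf{57} (2009), 970--986.

\bibitem{Pe16} M.~Peigney,
\emph{Improved bounds on the energy-minimizing strains in martensitic
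polycrystals}, Contin. Mech. Thermodyn. \textbf{28} (2016), 923--946.

\end{thebibliography}

\end{document}
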